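# The Sidorenko and common properties of linear systems are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saad and Wolf asked which systems of linear equations over $\mathbb F_p$ are Sidorenko and which are common. We prove that for every fixed prime $p\ge5$ both problems are algorithmically undecidable, as are their local versions. From a two-counter machine we construct an integer system. If the machine runs forever, the system is Sidorenko in every finite abelian group. If it halts, the system is not even locally common over any $\mathbb F_p$ with $p\ge 5$. We also disprove the classification over $\mathbb F_2$ conjectured by Frederickson and Yepremyan.

## 1. Introduction

For an integer matrix $L$ with $k$ columns, a finite abelian group $G$ and $f:G\to\mathbb R$, put
$$t_L(f)=\mathbb E_{x\in G^k:\,Lx=0}\ f(x_1)\cdots f(x_k).$$
The system $L$ is *Sidorenko* over $\mathbb F_p$ if $t_L(f)\ge(\mathbb Ef)^k$ for all $n$ and all $f:\mathbb F_p^n\to[0,1]$. It is *common* if $t_L(f)+t_L(1-f)\ge2^{1-k}$ for all such $f$.

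Following Altman [2], $L$ is *locally Sidorenko* if for each $\alpha\in(0,1)$ there is $\varepsilon>0$, independent of $n$, such that the first inequality holds whenever $\mathbb Ef=\alpha$ and $\|f-\alpha\|_\infty\le\varepsilon$. *Locally common* is defined in the same way from the second inequality, with $\alpha=1/2$. The Sidorenko property implies the other three, and each of the four implies local commonness.

A system is *irredundant* if its rows are independent, it has no zero column, and it implies no equation $x_i=x_j$ with $i\ne j$. For such systems the functional definitions of Sidorenko and common agree with the original ones in terms of sets and colourings [4, 5].

### Previous results

The problem of classifying Sidorenko and common systems goes back to Saad and Wolf [17]. The main known results are as follows.

- A single equation is Sidorenko exactly when its nonzero coefficients split into cancelling pairs. It is common exactly when it is Sidorenko or has odd length. Fox, Pham and Zhao [5] completed this classification.
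- Kamčev, Liebenau and Morrison [10] showed that a system whose shortest equation has odd length is not Sidorenko, and that certain tree-like systems are Sidorenko. They [11] and Versteegen [19] showed that systems containing a four-term progression are uncommon.
- Altman [2] showed that a $2\times k$ system whose $2\times2$ minors are all nonzero is not locally Sidorenko. For even $k$ and large $p$ such systems are uncommon, by Altman and Liebenau [3] and Dong, Li and Zhao [4]. The latter paper also classifies the common $2\times5$ systems for large $p$, apart from two cases.
- Frederickson and Yepremyan [6] conjectured that every irredundant translation-invariant system over $\mathbb F_2$ is Sidorenko. As of October 2026 this was open, and was the only conjectured classification over any field [7].

Undecidability is known for *arbitrary* linear or polynomial inequalities between densities. This is due to Hatami and Norin [9] for graphs and to Y. Li [15] for subsets of abelian groups. There the inequality is part of the input, and its signed coefficients encode a Diophantine equation. In our problems the inequality is fixed and only the system varies.

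### New results

A *two-counter machine* has finitely many states, including a start state and a halting state, and two counters that start at $0$. Each non-halting state carries one of two kinds of instruction, for a specified counter:

- increment it and go to $q'$;
- if it is zero go to $q'$, and otherwise decrement it and go to $q''$.

The halting problem for these machines is $\Sigma_1$-complete, and in particular undecidable [16].

**Theorem 1.** *There is an algorithm that takes a two-counter machine $\mathcal M$ and outputs an integer system $L$, irredundant modulo every odd prime, with the following properties. Let $k$ be its number of variables.*

*(a) If $\mathcal M$ does not halt, then $t_L(f)\ge(\mathbb Ef)^k$ for every finite abelian group $G$ and every $f:G\to[0,\infty)$.*

*(b) Suppose $\mathcal M$ halts, and let $\varepsilon>0$. Let $G=\mathbb F_p^n$ with $p\ge5$ and $n\ge n_0(\mathcal M,p,\varepsilon)$, or let $G=\mathbb Z/N\mathbb Z$ with $N\ge N_0(\mathcal M,\varepsilon)$. Then there is $g:G\to[-\varepsilon,\varepsilon]$ with $\mathbb Eg=0$ and*
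$$t_L(1+g)=t_L(1-g)<1.$$
*This value can be taken independent of $n$, respectively $N$.*

**Corollary 2.** *Fix a prime $p\ge5$, and consider irredundant systems over $\mathbb F_p$.*

1. *Each of the properties Sidorenko, common, locally Sidorenko and locally common is undecidable. The first two are $\Pi_1$-complete.*
2. *No computable function of $k$ bounds the least dimension $n$ in which a non-Sidorenko (or uncommon) system in $k$ variables violates its inequality.*
3. *For every consistent, recursively axiomatised extension of Peano arithmetic, there is a Sidorenko system that the theory cannot even prove to be common.*

So the classification problem has no effective solution for $p\ge5$. Over $\mathbb F_2$, the conjectured solution is false.

**Theorem 3.** *The irredundant translation-invariant system*
$$x_1+x_2+x_3+x_4=x_1+x_2+x_5+x_6=x_1+x_3+x_5+x_7=0$$
*is not Sidorenko over $\mathbb F_2$.*

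We do not settle decidability for $p=2,3$, or for a fixed number of equations.

### Method

The proof of Theorem 1 has four steps.

1. We encode non-halting as an unconditional entropy inequality (§3). Each step of the machine doubles an entropy, while the error per step grows only linearly. The total error is therefore bounded independently of the running time.
2. We convert this into an inequality between two weighted counts of linear patterns (§4).
3. We apply that inequality in frequency space, and turn it into a Sidorenko inequality for a function of several variables (§5).
4. We simulate this function by a function of one variable (§6).

Several ingredients have precedents. *Conditional* information inequalities were proved undecidable by C. T. Li [13] and by Kühne and Yashfe [20]. The rules of §3 are applied as in the "chase" of database theory. Entropy inequalities are related to comparisons of homomorphism counts in [1, 12]. Section 4 adapts Tao's entropic Balog–Szemerédi–Gowers argument [18], in the form used in [8]. Lemma 6 is in the style of Li and Szegedy [14]. Designing counterexamples in frequency space follows [2, 4, 5].

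## 2. Notation

A *pattern* of arity $r$ in $m$ variables is a list $P=(\lambda_1,\dots,\lambda_n)$ of integer $r\times m$ matrices whose rows together generate $\mathbb Z^m$. In other words, each variable is an integer combination of the coordinates of the $\lambda_ix$. The *length* of $P$ is $|P|=n$. For an abelian group $\Gamma$ and a finitely supported $F:\Gamma^r\to\mathbb C$, put
$$N_P(F)=\sum_{x\in\Gamma^m}\prod_{i=1}^nF(\lambda_ix).$$
We often specify a pattern by writing down $N_P$. We write $P\sqcup Q$ for the union of patterns on disjoint sets of variables, and $8P$ for eight disjoint copies of $P$.

Let $\Gamma$ be the dual of $G$, written additively, and let $\hat f(\gamma)=\mathbb E_xf(x)\overline{\gamma(x)}$. We identify a pattern of arity 1 with the system $L$ whose columns are the $\lambda_i^T$. The annihilator of $\ker L$ is the image of the injective map $L^T$, so
$$t_L(f)=N_L(\hat f).\tag{1}$$
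A *density* is a nonnegative function of mean 1. We use the following standard facts.

**(F)** If $f$ is a density on $G^r$, then $x\mapsto\prod_i\hat f(\lambda_ix)$ is the Fourier transform of a density on $G^m$. This is the density of $\sum_i\lambda_i^TX_i$, where the $X_i$ are independent with density $f$.

**(E1)** If $w\ge0$ is a nonzero function on a finite set, then $H(T)+\mathbb E\log w(T)\le\log\sum w$ for every random element $T$ of that set. Equality holds if the law of $T$ is proportional to $w$.

**(E2)** If $T_0$ is a function of $T_1$ and also a function of $T_2$, then $H(T_0)+H(T_1,T_2)\le H(T_1)+H(T_2)$. The same holds conditionally.

Here $H$ is Shannon entropy, and $I$ will denote mutual information.

## 3. An entropy inequality that expresses non-halting

Let $P=(\lambda_i)$ be a pattern of arity $r$, let $\Gamma$ be a finite abelian group, and let $Z$ be a random element of $\Gamma^r$. Take $x$ uniform in $\Gamma^m$ and copies $Z_i$ of $Z$, all independent. Define the *observations* $O_P$ and the quantity $h_Z(P)$ by
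$$O_P=(\lambda_ix+Z_i)_i,\qquad h_Z(P)=H(x\mid O_P).$$
For a finite-dimensional vector space $V$ and a subspace $U\le V^r$, put
$$\dim_U(P)=\dim\{x\in V^m:\lambda_ix\in U\text{ for all }i\}.$$
Both $h_Z$ and $\dim_U$ are additive under $\sqcup$.

**Proposition 4.** *From $\mathcal M$ one can compute patterns $P,Q$ of a common arity $r$ such that:*

*(a) if $\mathcal M$ does not halt, then $h_Z(P)\le h_Z(Q)$ for all $\Gamma$ and $Z$;*

*(b) if $\mathcal M$ halts, then over every field there are $V$ and $U$ with $\dim_U(P)>\dim_U(Q)$.*

### Construction

Take a unary symbol $\mathsf{Zero}$, a binary symbol $\mathsf{Dec}$, a ternary symbol $\mathsf{Pair}$, and binary symbols $\mathsf S_q,\mathsf S'_q$ for each state $q$. Let $r$ be the sum of their arities, and give each symbol its own block of the $r$ coordinates.

An *atom* is a symbol whose arguments are variables or $0$. It stands for the vector of length $r$ with these arguments in the symbol's block and zeros elsewhere. A *formula* is a finite list of atoms. It is thus a pattern of arity $r$ in the variables that occur in it.

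A *rule* $\alpha\Rightarrow\beta$ is a pair of formulas. The variables of $\beta$ that do not occur in $\alpha$ are called *new*. We use the following rules.

**(R1)** For each non-halting state $q$:
$$\mathsf S_q(x_0,y_0),\ \mathsf S_q(x_1,y_1)\ \Rightarrow\ \mathsf{Pair}(x_0,x_1,x),\ \mathsf{Pair}(y_0,y_1,y),\ \mathsf S'_q(x,y).$$

**(R2)** $\mathsf{Pair}(x_0,x_1,x),\ \mathsf{Dec}(x_0,x_0'),\ \mathsf{Dec}(x_1,x_1')\ \Rightarrow\ \mathsf{Pair}(x_0',x_1',x'),\ \mathsf{Dec}(x,x')$.

**(R3)** $\mathsf{Pair}(x_0,x_1,x),\ \mathsf{Zero}(x_0),\ \mathsf{Zero}(x_1)\ \Rightarrow\ \mathsf{Zero}(x)$.

**(R4)** If $q$ increments the first counter:
$$\mathsf S'_q(x,y)\ \Rightarrow\ \mathsf{Dec}(x',x),\ \mathsf S_{q'}(x',y).$$
If $q$ tests the first counter, the two rules
$$\mathsf S'_q(x,y),\ \mathsf{Zero}(x)\Rightarrow\mathsf S_{q'}(x,y)\qquad\text{and}\qquad \mathsf S'_q(x,y),\ \mathsf{Dec}(x,x')\Rightarrow\mathsf S_{q''}(x',y).$$
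Instructions for the second counter give the same rules acting on the second argument.

For a rule, let $\alpha\wedge\beta$ be the concatenated formula. Let $\beta_0$ be obtained from $\beta$ by replacing the variables of $\alpha$ by $0$. Put
$$K=\mathsf{Pair}(x_0,x_1,0)\sqcup\mathsf{Dec}(x,0)\sqcup\mathsf{Dec}(0,x').$$

Let $(q_t,a_t,b_t)$ be the state and the counter values at time $t$, so that $a_t+b_t\le t$. Let $\phi_t$ be the formula consisting of $\mathsf S_{q_t}(x^0,y^0)$ and the two chains
$$\mathsf{Dec}(x^0,x^1),\dots,\mathsf{Dec}(x^{a_t-1},x^{a_t}),\ \mathsf{Zero}(x^{a_t}),$$
$$\mathsf{Dec}(y^0,y^1),\dots,\mathsf{Dec}(y^{b_t-1},y^{b_t}),\ \mathsf{Zero}(y^{b_t}).$$
We call $x^0,y^0$ its *roots*. Finally, with unions taken over all rules, define
$$P=\phi_0\sqcup8\bigsqcup(\alpha\wedge\beta),\qquad Q=8\Big(K\sqcup\bigsqcup(\alpha\sqcup\beta_0)\Big).$$

### Proof of (a)

Write $h=h_Z$. Consider a rule, let $x$ be the tuple of variables of $\alpha$, and let $y$ be the tuple of new variables. Given $x$, we can subtract its contribution from the observations. Hence $H(y\mid x,O_\alpha,O_\beta)=h(\beta_0)$, and the chain rule gives
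$$h(\alpha)+h(\beta_0)-h(\alpha\wedge\beta)=I(x;O_\beta\mid O_\alpha)\ge0.$$
Call this the *defect* of the rule. Let $D$ be $h(K)$ plus the sum of all the defects. Then $h(Q)-h(P)=8D-h(\phi_0)$, so we must prove $h(\phi_0)\le8D$.

Suppose a formula $\theta$ contains a copy of $\alpha$, on distinct variables $x$. To *apply* the rule is to append the corresponding copy of $\beta$, using fresh variables for the new ones. Given $x$, the observations $O_\beta$ are independent of all variables and observations of $\theta$. So for any tuple $w$ of variables of $\theta$,
$$I(w;O_\beta\mid O_\theta)\le H(O_\beta\mid O_\alpha)-H(O_\beta\mid x)=I(x;O_\beta\mid O_\alpha)\le D.\tag{2}$$
Thus one application lowers the conditional entropy of $w$ by at most $D$.

Let $e_t=H(x^0,y^0\mid O_{\phi_t})$. We claim that
$$e_{t+1}\ge2e_t-(t+7)D.\tag{3}$$
Start from two disjoint copies of $\phi_t$, and let $w$ consist of their four roots. The conditional entropy of $w$ is $2e_t$.

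Apply (R1), creating variables $x,y$. Apply (R2) $a_t$ times along the two $x$-chains and $b_t$ times along the two $y$-chains, and apply (R3) at the end of each pair of chains. Now $x$ and $y$ head chains of lengths $a_t$ and $b_t$ that end in $\mathsf{Zero}$ atoms. Finally, apply the rule in (R4) that corresponds to the step taken at time $t$.

The resulting formula $\theta$ contains a copy of $\phi_{t+1}$. Let $w'$ be the roots of that copy. We made $a_t+b_t+4\le t+4$ applications, so (2) gives
$$H(w\mid O_\theta)\ge2e_t-(t+4)D.$$
The two $\mathsf{Pair}$ atoms created by (R1) give $H(w\mid x,y,O_\theta)\le2h(K)$. The pair $w'$ either equals $(x,y)$ or differs from it in one variable, and then the old and new variables are joined by a $\mathsf{Dec}$ atom. So $H(x,y\mid w',O_\theta)\le h(K)$. Therefore
$$e_{t+1}\ge H(w'\mid O_\theta)\ge H(w\mid O_\theta)-H(w\mid w',O_\theta)\ge2e_t-(t+7)D,$$
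which is (3).

Since $\mathcal M$ never halts, (3) holds for every $t$. Also $e_t\le2\log|\Gamma|$, so $2^{-t}e_t\to0$. Hence
$$h(\phi_0)=e_0\le\sum_{t\ge0}\frac{t+7}{2^{t+1}}\,D=8D.\qquad\square$$

### Proof of (b)

Suppose $\mathcal M$ halts at time $t^*$. Let $V$ have basis $v_{\omega,a}$, where $\omega$ is a binary word of length at most $t^*$ and $0\le a\le t^*$. Interpret each symbol as a subspace, with the following spanning vectors:

- $\mathsf{Zero}$: all $v_{\omega,0}$.
- $\mathsf{Dec}$: all $(v_{\omega,a+1},v_{\omega,a})$ with $a<t^*$.
- $\mathsf{Pair}$: all $(v_{\omega,a},0,v_{\omega0,a})$ and $(0,v_{\omega,a},v_{\omega1,a})$ with $|\omega|<t^*$.
- $\mathsf S_q$: all $(v_{\omega,a_t},v_{\omega,b_t})$ with $q_t=q$ and $|\omega|=t$.
- $\mathsf S'_q$: all $(v_{\omega,a_t},v_{\omega,b_t})$ with $q_t=q$ and $|\omega|=t+1$.

Let $U\le V^r$ be the product of these subspaces.

We check that, for each rule, every solution of $\alpha$ extends to a solution of $\alpha\wedge\beta$. For (R1), a non-halting state occurs only at times $t<t^*$, so a letter can be appended to every word involved. For (R2) and (R3), appending a letter to $\omega$ commutes with lowering $a$, and preserves the condition $a=0$.

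For (R4), the spanning vectors of $\mathsf S'_q$ involve distinct words. So the condition $\mathsf{Zero}(x)$ forces only times with $a_t=0$ to occur, and $\mathsf{Dec}(x,x')$ forces only times with $a_t>0$ to occur. The same holds for the second counter. In every case, each spanning vector that occurs is carried to $(v_{\omega,a_{t+1}},v_{\omega,b_{t+1}})\in\mathsf S_{q_{t+1}}$, as required.

By rank–nullity, $\dim_U(\alpha\wedge\beta)=\dim_U(\alpha)+\dim_U(\beta_0)$ for every rule. Also $\dim_U(K)=0$. Hence $\dim_U(P)-\dim_U(Q)=\dim_U(\phi_0)$. This is positive, because $(v_{\emptyset,0},v_{\emptyset,0})$ solves $\phi_0$. $\square$

## 4. From entropy to weighted counts

**Proposition 5.** *From $\mathcal M$ one can compute patterns $A,B$ of arity $r$ and of the same length $\ell$ such that:*

*(a) if $\mathcal M$ does not halt, then $N_A(F)\le N_B(F)$ for every finite abelian $\Gamma$ and every $F:\Gamma^r\to[0,\infty)$;*

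*(b) if $\mathcal M$ halts and $R$ is $\mathbb Z$ or $\mathbb F_p$, then $N_A(1_S)/N_B(1_S)$ is unbounded as $b$ ranges over positive integers and $S$ over finite subsets of $(R^b)^r$ containing $0$.*

### Construction

Write $P=(\lambda_1,\dots,\lambda_n)$ and $Q=(\mu_1,\dots,\mu_{n'})$, and set $\lambda_0=0$. Put $C=3(n+1)(4n+n'+1)$ and $\pi=F^{6(n+1)}$. Define
$$\kappa(y)=\sum_{x,x'\in\Gamma^r}\pi(x')^{2/3}\,\pi(x+x')^{2/3}\prod_{i=0}^n\pi(x+\lambda_iy)^{2/(3n+3)},$$
$$N_A(F)=\sum_y\kappa(y)^C,$$
$$N_B(F)=\Big(\sum_{z\in\Gamma^r}\pi(z)\Big)^{2C-n'}\sum_y\prod_{i=1}^{n'}\sum_{z\in\Gamma^r}\pi(z)^{1/2}\pi(z+\mu_iy)^{1/2}.$$
In $N_A$, $y$ ranges over the assignments to the variables of $P$, and in $N_B$ over those of $Q$. Each displayed power of $\pi$ denotes the corresponding positive integer power of $F$. Expanding therefore gives patterns $A$ and $B$. Both have degree $2C$ in $\pi$, so they have the same length.

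### Proof of (b)

For a subspace $U$, the definitions give
$$\dim_U(A)=\dim_U(P)+2C\dim U,\qquad\dim_U(B)=\dim_U(Q)+2C\dim U.$$
Take $U$ from Proposition 4(b), so that $\dim_U(A)>\dim_U(B)$. Over $\mathbb F_p$, let $S$ be the direct sum of $j$ copies of $U$. The ratio is then at least $p^j$.

For $R=\mathbb Z$, take $V=\mathbb Q^b$, and let $S$ be the set of integer points of $U$ with entries in $[-T,T]$. Counting lattice points in a rational subspace gives $N_A(1_S)\asymp T^{\dim_U(A)}$ as $T\to\infty$, and likewise for $B$. $\square$

### Proof of (a)

We may assume $N_A(F)>0$ and, by homogeneity, $\sum\pi=1$. For a random element $T$ of the support of $\pi$, put $c(T)=-\mathbb E\log\pi(T)$. By (E1), $c(T)\ge H(T)$.

**Step 1: two general bounds.** Let $Y$ be a random assignment to the variables of $P$, and let $Z$ be an independent random element of the support of $\pi$. We show that
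$$H(Y)\le h_Z(P)+\sum_{i=1}^n\big(H(\lambda_iY+Z)-H(Z)\big),\tag{4}$$
$$h_Z(Q)\le\log N_B(F)+n'\big(c(Z)-H(Z)\big).\tag{5}$$

For (4), let $O=(\lambda_iY+Z_i)_i$, where the $Z_i$ are independent copies of $Z$. By subadditivity, $I(Y;O)=H(O)-nH(Z)$ is at most the sum in (4). Let $T$ be a uniform assignment, independent of everything else. Then $Y+T$ is uniform, and conditioning additionally on $T$ gives
$$h_Z(P)=H\big(Y+T\mid(\lambda_i(Y+T)+Z_i)_i\big)\ge H(Y\mid O).$$
This proves (4).

For (5), take $(x,(Z_i))$ as in the definition of $h_Z(Q)$. Let $(x',(Z_i'))$ be a conditionally independent copy given $O_Q$, and put $y=x-x'$. Then $Z_i+\mu_iy=Z_i'$ has the law of $Z$. Moreover,
$$H(y,(Z_i))\ge n'H(Z)+H(x'\mid x,(Z_i))=n'H(Z)+h_Z(Q).$$
Applying (E1) to $(y,(Z_i))$ and the sum defining $N_B(F)$ gives (5).

By Proposition 4(a), these bounds combine to give
$$H(Y)\le\log N_B(F)+\sum_{i=1}^n\big(H(\lambda_iY+Z)-H(Z)\big)+n'\big(c(Z)-H(Z)\big).\tag{6}$$

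**Step 2: the distribution defined by $A$.** Now let $Y$ have law proportional to $\kappa^C$. Given $Y=y$, let $(X,X')$ have law proportional to the summand of $\kappa(y)$. Put
$$X_i=X+\lambda_iY,\quad W=X+X',\quad H_0=H(X,X'\mid Y),\quad\Delta=-3(n+1)\,\mathbb E\log\kappa(Y).$$
The equality case of (E1) gives
$$\log N_A(F)=H(Y)-(4n+n'+1)\Delta\tag{7}$$
and
$$\Delta=\sum_{i=0}^n\Big([c(X_i)+c(X')-H_0]+[c(X_i)+c(W)-H_0]+[c(X')+c(W)-H_0]\Big).$$
Given $Y$, any two of $X_i,X',W$ determine $(X,X')$. So every bracket is nonnegative, and hence every bracket is at most $\Delta$. In particular, since $H(W\mid Y)\ge H_0-c(X')$,
$$I(W;Y)\le\Delta.\tag{8}$$

Choose $Z$ so that $(W,Z)$ has the law of $(W,X')$, and so that $Z$ is independent of $(Y,X,X')$ given $W$. Put $H_1=H(Z\mid W)$. Then
$$H_1\ge H(X'\mid W,Y)=H(X\mid W,Y)\ge H_0-c(W).$$
The bounds on the brackets therefore give
$$c(X)\le H_1+\Delta,\qquad c(Z)=c(X')\le H_1+\Delta,\qquad c(X_i)\le H(X\mid W,Y)+\Delta.\tag{9}$$

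**Step 3: bounding the sums.** The variable $X-Z=(W-Z)-X'$ is a function of $(X,Z)$ and also of $(W-Z,X')$. The variable $W-Z$ has the law of $X$. So (E2) gives
$$H(X-Z)+H(X,X',Z)\le2\big(c(X)+c(X')\big)\le(H_0+\Delta)+(2H_1+2\Delta).$$
Since $H(X,X',Z)=H(X,X')+H_1\ge H_0+H_1$, we obtain
$$H(X-Z)\le H_1+3\Delta.$$

Next, $\lambda_iY+Z$ is a function of $(X_i,X-Z)$ and also of $(Y,Z)$. These two pairs together determine $(X,Y,Z)$. Apply (E2) conditionally on $W$, and use $H(X\mid W,Y,Z)=H(X\mid W,Y)$. With (9), this gives
$$H(\lambda_iY+Z\mid W)\le c(X_i)+H(X-Z)-H(X\mid W,Y)\le H_1+4\Delta.\tag{10}$$

**Step 4: conclusion.** Given any value of $W$, the variables $Y$ and $Z$ are independent. Apply (6) to their conditional laws and average over $W$. By (9) and (10),
$$H(Y\mid W)\le\log N_B(F)+(4n+n')\Delta.$$
Together with (7) and (8), this gives $\log N_A(F)\le\log N_B(F)$. $\square$

## 5. A Sidorenko inequality in several variables

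For a finitely supported $\omega:\Gamma^3\to\mathbb C$, put
$$\nu_\omega(\zeta)=\sum_{\alpha,\beta\in\Gamma}\omega(-\zeta,\alpha,0)\,\omega(\zeta,0,\beta)\,\omega(0,-\alpha,-\beta).$$
This multiplier can take negative values, even when $\omega$ is the Fourier transform of a density. It nevertheless satisfies the following lower bound.

**Lemma 6.** *Let $G,G'$ be finite abelian groups, let $u$ be a density on $G\times G'$, and let $w$ be a density on $G^3$. Then*
$$T:=\sum_{\zeta,\theta}\nu_{\hat w}(\zeta)\,|\hat u(\zeta,\theta)|^2$$
*is real, and $T\ge1/\mathbb Eu^2$.*

*Proof.* Consider the density $\rho(s,z,x,y_1,y_2)=u(s+x,z)\,w(x,y_1,y_2)$. Let $\rho_1(s,z,y_1)$ and $\rho_2(s,z,y_2)$ be its marginal densities. Fourier expansion gives
$$\hat\rho_1(\zeta,\theta,\alpha)=\hat u(\zeta,\theta)\hat w(-\zeta,\alpha,0),\qquad\hat\rho_2(\zeta,\theta,\beta)=\hat u(\zeta,\theta)\hat w(-\zeta,0,\beta).$$
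Consequently
$$T=\mathbb E\big[w(x,y_1,y_2)\,\rho_1(s,z,y_1)\,\rho_2(s,z,y_2)\big].$$
Write $\mathbb E_\rho$ for expectation under $\rho$. Restricting to the support of $\rho$ and using Jensen's inequality,
$$T\ge\mathbb E_\rho\frac{\rho_1\rho_2}{u(s+x,z)}\ge\exp\big(\mathbb E[\rho_1\log\rho_1]+\mathbb E[\rho_2\log\rho_2]-\mathbb E[u\log u]\big).$$
Here we used that $(s+x,z)$ has density $u$ under $\rho$. By Jensen's inequality again, $\mathbb E[\rho_i\log\rho_i]\ge0$ and $\mathbb E[u\log u]\le\log\mathbb Eu^2$. $\square$

**Proposition 7.** *From $\mathcal M$ one can compute a pattern $\Theta$ of arity $d=r+4$ with the following properties.*

*(a) If $\mathcal M$ does not halt, then $N_\Theta(\hat\Phi)\ge(\mathbb E\Phi)^{|\Theta|}$ for every finite abelian $G$ and every $\Phi:G^d\to[0,\infty)$.*

*(b) Suppose $\mathcal M$ halts. Let $R$ be $\mathbb Z$ or $\mathbb F_p$ with $p$ odd, and let $J\ge1$ and $\varepsilon>0$. Then there are $\Gamma_0=R^b$ and an even, finitely supported $F:\Gamma_0^d\to\mathbb R$ such that*
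$$F(0)=1,\qquad N_\Theta(F)<1,\qquad\sum_{\xi\ne0}|F(\xi)|^{1/J}\le\varepsilon,$$
*and $F(\xi)\ge0$ whenever $\xi_1=0$.*

*Proof.* Write $\Gamma^d=\Gamma^3\times\Gamma\times\Gamma^r$. Given $F$, put
$$\omega=F(\,\cdot\,;0,0),\qquad F_\zeta(y)=F(0;\zeta,y)\,F(0;-\zeta,-y),$$
and define
$$N_\Theta(F)=\Big(\sum_{\zeta\in\Gamma}\nu_\omega(\zeta)N_A(F_\zeta)\Big)\Big(\sum_{\zeta\in\Gamma}N_B(F_\zeta)\Big).\tag{11}$$
Expanding the right side shows that this defines a pattern.

(a) By homogeneity, assume $\mathbb E\Phi=1$, and take $F=\hat\Phi$. Let $w$ and $v$ be the marginal densities of $\Phi$ on $G^3$ and on $G^{1+r}$. Then $\omega=\hat w$ and $F_\zeta=|\hat v(\zeta,\cdot)|^2$.

Write $A=(A_1,\dots,A_\ell)$. By (F), there is a density $u$ with $\hat u(\zeta,\theta)=\prod_i\hat v(\zeta,A_i\theta)$. It satisfies $\sum_\theta|\hat u(\zeta,\theta)|^2=N_A(F_\zeta)$. By Lemma 6, the first factor in (11) is at least $1/\mathbb Eu^2$. By Proposition 5(a) and Parseval's identity, the second is at least $\sum_\zeta N_A(F_\zeta)=\mathbb Eu^2$.

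(b) Make three choices in order:

- choose $\tau>0$ with $6\tau^{1/J}\le\varepsilon/2$;
- by Proposition 5(b), choose $\Gamma_0$ and $S\subseteq\Gamma_0^r$ with $\tau^3N_A(1_S)\ge N_B(1_S)>0$;
- choose $\delta>0$ with $2|S|\delta^{1/J}\le\varepsilon/2$.

Fix a nonzero $\gamma\in\Gamma_0$. Define $F$ to be

- $1$ at $0$;
- $-\tau$ at $\pm(-\gamma,\gamma,0;0,0)$;
- $\tau$ at $\pm(\gamma,0,\gamma;0,0)$ and at $\pm(0,\gamma,\gamma;0,0)$;
- $\delta$ at $\pm(0;\gamma,y)$ for each $y\in S$;
- $0$ elsewhere.

Then $\nu_\omega(0)=1$ and $\nu_\omega(\pm\gamma)=-\tau^3$. Also $F_0=1_{\{0\}}$ and $F_{\pm\gamma}=\delta^21_{\pm S}$, and all other $F_\zeta$ vanish. Hence
$$N_\Theta(F)=\big(1-2\delta^{2\ell}\tau^3N_A(1_S)\big)\big(1+2\delta^{2\ell}N_B(1_S)\big)\le1-4\delta^{4\ell}N_B(1_S)^2<1.$$
The remaining properties hold by construction. $\square$

## 6. Reduction to one variable

Let $M=6d+1$, so that $M\ge31$, and let $e_1,\dots,e_M$ be the standard basis of $\mathbb Z^M$. The *core vectors* are
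$$e_i,\qquad e_i\pm e_j\ \ (i<j),\qquad z_j=(\underbrace{2,\dots,2}_{j},1,\dots,1)\ \ (1\le j\le M).$$
For $1\le j\le d$, put
$$a_j=e_{6j-4}+e_{6j-3}-e_{6j-2},\qquad a_j'=e_{6j-1}+e_{6j}-e_{6j+1}.$$
These $2d$ vectors have disjoint supports, all avoiding the first coordinate.

View $\eta\in\Gamma^M$ as a homomorphism $\mathbb Z^M\to\Gamma$, and let $\xi\in\Gamma^d$. Let $\psi_1,\dots,\psi_J$ be the following list of linear forms in $(\eta,\xi)$:

- $\pm\eta(v)$, for each core vector $v$;
- $\pm(\eta(a_j)+\xi_j)$ and $\pm(\eta(a_j')+2\xi_j)$, for $1\le j\le d$;
- two further forms, $\eta(e_1+e_2)+\xi_1$ and $-\eta(e_1+e_2)$.

The number $J$ is even, and the list is a pattern of arity 1. For a finitely supported $\varphi:\Gamma\to\mathbb C$, define
$$\mathcal D\varphi(\xi)=\sum_{\eta\in\Gamma^M}\prod_{i=1}^J\varphi(\psi_i(\eta,\xi)).$$

**Lemma 8.** *If $f$ is a density on $G$, then $\mathcal D\hat f=\hat\Phi$ for some $\Phi:G^d\to[0,\infty)$ with $\mathbb E\Phi\ge1$.*

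*Proof.* By (F), $\prod_i\hat f(\psi_i(\eta,\xi))$ is the Fourier transform of a density $\Psi$ on $G^M\times G^d$. Take $\Phi=\Psi(0,\cdot)$. When $\xi=0$, the forms split into opposite pairs. So every term of $\mathbb E\Phi=\mathcal D\hat f(0)$ is nonnegative, and the term with $\eta=0$ equals 1. $\square$

For the rest of this section, $R$ is $\mathbb Z$ or $\mathbb F_p$ with $p\ge5$. In $R$, the elements $0,\pm1,\pm2$ are distinct, $3\ne0$, and $4\notin\{0,\pm2\}$.

Let $\Gamma_1=\bigoplus_{\sigma\in\Sigma}R^M$ be a finite direct sum of *blocks*, and let $\iota_\sigma:\mathbb Z^M\to\Gamma_1$ be the natural map onto block $\sigma$. Let $\Omega$ consist of $0$ and all $\pm\iota_\sigma(v)$, where $v$ is a core vector, an $a_j$ or an $a_j'$.

**Lemma 9.** *Let $(\eta,\xi)\in\Gamma_1^M\times\Gamma_1^d$. If $\psi_i(\eta,\xi)\in\Omega$ for all $i$, then $\xi=0$, and either $\eta=0$ or $\eta=\pm\iota_\sigma$ for some $\sigma$.*

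*Proof.* Call the vectors $\pm\iota_\sigma(z_j)$ *long*, and the other elements of $\Omega$ *short*. A short vector has at most three nonzero entries, each equal to $\pm1$. The support of a long vector is a whole block, and its first entry in that block is $\pm2$. It follows that
$$y\in\Omega\ \text{ and }\ 2y\in\Omega\quad\Longrightarrow\quad y=0.\tag{12}$$

*Claim. If $u,v$ are nonzero and $u,v,u+v,u-v\in\Omega$, then $u$ and $v$ are short and have disjoint supports.*

Suppose both are long. They lie in the same block, since every element of $\Omega$ is supported in one block. Then one of $u\pm v$ has full support in that block and first entry $\pm4$, which is impossible.

Suppose $u$ is long and $v$ is short. We may assume that the nonzero entries of $u$ lie in $\{1,2\}$. Both of $u\pm v$ agree with $u$ in at least $M-3$ nonzero entries. So they are long, lie in the same block as $u$, and have entries in $\{1,2\}$ there. But $u-v,u,u+v$ take three distinct values at any coordinate in the support of $v$, a contradiction.

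So both are short. If their supports meet, then one of $u\pm v$ has an entry $\pm2$ and at most six nonzero entries. This is impossible, and the claim follows.

*Determining $\eta$.* Put $u_i=\eta(e_i)$. If some $u_i$ is long, then the others vanish by the claim, and $\eta(z_M)=2u_i$ contradicts (12). So the $u_i$ are short and have disjoint supports. Hence $\eta(z_M)=2\sum u_i$ has entries in $\{0,\pm2\}$, and so equals $0$ or some $\pm\iota_\sigma(z_M)$.

In the first case $\eta=0$. Then $\xi_j,2\xi_j\in\Omega$ for every $j$, so $\xi=0$ by (12).

In the second case, we may negate $(\eta,\xi)$ and assume $\eta(z_M)=\iota_\sigma(z_M)$. The $u_i$ are then indicator vectors of disjoint sets that cover block $\sigma$. Every $0/1$ vector in $\Omega$ has support of size at most two, and this applies to each $u_i$ and each $u_i+u_j$ with $i\ne j$. So at least two of the sets are nonempty, and none has size two. All $M$ sets are therefore singletons, and $\eta$ is $\iota_\sigma$ composed with a permutation of the coordinates.

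Now $\eta(z_j)$ has $j$ entries equal to 2 and $M-j$ equal to 1, so it equals $\iota_\sigma(z_j)$. The permutation thus preserves every initial segment, and $\eta=\iota_\sigma$.

*Determining $\xi$.* Fix $j$, and write $a=\iota_\sigma(a_j)$ and $a'=\iota_\sigma(a_j')$. The vectors
$$u=a+\xi_j,\qquad u'=a'+2\xi_j=a'-2a+2u$$
both lie in $\Omega$. If $u$ were long, then $u'$ would have at least $M-6$ nonzero entries in the block of $u$, with first entry $\pm4$. This is impossible, so $u$ is short. Then $u'$ has at most nine nonzero entries, so it too is short.

On the support of $a'$, the entries of $u'$ lie in $\{\pm1,\pm3\}$ and so are nonzero. Hence $u'=\pm a'$. If $u'=-a'$, then $u=a-a'$ has six nonzero entries, which is impossible. So $u'=a'$ and $\xi_j=0$. $\square$

**Lemma 10.** *Let $\Gamma_0=R^b$. Let $F:\Gamma_0^d\to\mathbb R$ be even and finitely supported, with $F(0)=1$ and with $F(\xi)\ge0$ whenever $\xi_1=0$. Then there are $\Gamma=\Gamma_0\oplus\Gamma_1\cong R^{b'}$ and an even, finitely supported $\chi:\Gamma\to\mathbb R$ with $\chi(0)=0$ such that*
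$$\mathcal D(1_{\{0\}}+\chi)=\mathcal D(1_{\{0\}}-\chi)=F,\qquad\sum|\chi|\le J\sum_{\xi\ne0}|F(\xi)|^{1/J}.$$
*Here $F$ is extended by zero to $\Gamma^d$.*

*Proof.* Let $\Sigma$ contain one element of each pair $\pm\sigma$ in $\operatorname{supp}F\setminus\{0\}$, and form $\Gamma_1$ as above. The sets
$$\Lambda_\sigma=\{\pm\psi_i(\iota_\sigma,\sigma):1\le i\le J\}\subseteq\Gamma$$
are disjoint, and their elements project to nonzero elements of $\Omega$.

Put $\chi=|F(\sigma)|^{1/J}$ on each $\Lambda_\sigma$, and $\chi=0$ elsewhere, with one exception. If $F(\sigma)<0$, change the sign of $\chi$ at the two points $\pm(\iota_\sigma(e_1+e_2)+\sigma_1)$. In that case $\sigma_1\ne0$, so exactly one of the $J$ values $\psi_i(\iota_\sigma,\sigma)$ is affected. The bound on $\sum|\chi|$ follows from $|\Lambda_\sigma|\le2J$.

Suppose $(\eta,\xi)$ contributes a nonzero term to $\mathcal D(1_{\{0\}}\pm\chi)$. Apply Lemma 9 to its projection to $\Gamma_1$. If the projection is zero, then every $\psi_i(\eta,\xi)$ vanishes, so $(\eta,\xi)=0$ and the term equals 1.

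Otherwise the projection is $\pm(\iota_\sigma,0)$ for some $\sigma$. The support of $\chi$ has exactly one point above $\iota_\sigma(e_i)$, namely that vector itself. It has exactly one point above $\iota_\sigma(a_j)$, namely $\iota_\sigma(a_j)+\sigma_j$. Hence $(\eta,\xi)=\pm(\iota_\sigma,\sigma)$. Each of these terms equals $F(\sigma)$, for either sign of $\chi$, because $J$ is even. $\square$

## 7. Proofs of Theorem 1 and Corollary 2

Define $L$ by
$$N_L(\varphi)=N_\Theta(\mathcal D\varphi).$$
Expanding the right side introduces a fresh tuple $\eta$ for each matrix of $\Theta$. Since $(\psi_i)$ and $\Theta$ are patterns, the result is a pattern of arity 1 and length $k=J|\Theta|$. It is computable from $\mathcal M$.

**Irredundancy.** Let $p$ be odd. The rows of $L$ are independent modulo $p$, because $L$ is a pattern. No column vanishes, because each $\psi_i$ has an $\eta$-coefficient equal to $\pm1$ or $\pm2$.

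A nonzero vector in the row space includes the values of all the $\psi_i$ at some nonzero $(\eta,\xi)$ over $\mathbb F_p$. At least four of these values are nonzero. If $\eta(e_i)\ne0$, fix $j\ne i$ and take $\pm\eta(e_i)$ together with either $\pm\eta(e_j)$ or $\pm\eta(e_i+e_j)$. If $\eta=0$, take $\pm\xi_j$ and $\pm2\xi_j$ for some $\xi_j\ne0$. So $L$ implies no equation $x_i=x_j$.

**Part (a).** By homogeneity, assume $\mathbb Ef=1$. By (1), Lemma 8 and Proposition 7(a),
$$t_L(f)=N_\Theta(\hat\Phi)\ge(\mathbb E\Phi)^{|\Theta|}\ge1.$$

**Part (b).** Apply Proposition 7(b) with $\varepsilon/J$ in place of $\varepsilon$, and then apply Lemma 10. Extending $F$ by zero does not change $N_\Theta(F)$, because $\Theta$ is a pattern. We obtain a real, even, finitely supported $\chi$ on $R^{b'}$ with
$$\chi(0)=0,\qquad\sum|\chi|\le\varepsilon,\qquad N_L(1_{\{0\}}+\chi)=N_L(1_{\{0\}}-\chi)<1.\tag{13}$$
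If $R=\mathbb F_p$, define $g$ on $\mathbb F_p^{b'}$ by $\hat g=\chi$. By (1), it has the required properties. They are preserved on pulling $g$ back along a linear surjection $\mathbb F_p^n\to\mathbb F_p^{b'}$.

For cyclic groups, take $R=\mathbb Z$ and transfer $\chi$ as in [4]. Since $L^T$ has an integer left inverse, there is an integer matrix $L'$ with $\operatorname{im}L^T=\ker L'$ over every abelian group. Put $\Lambda=\{0\}\cup\operatorname{supp}\chi$. The two counts in (13) are sums over those $y\in\Lambda^k$ with $L'y=0$.

Choose a homomorphism $\mathbb Z^{b'}\to\mathbb Z$ that is injective on $\Lambda$ and is nonzero on every nonzero entry of every $L'y$ with $y\in\Lambda^k$. This only requires avoiding finitely many hyperplanes. For all large $N$, its reduction modulo $N$ has the same two properties. Pushing $\chi$ forward to $\mathbb Z/N\mathbb Z$ then preserves (13), with the same value, and we again take $\hat g=\chi$. This proves Theorem 1. $\square$

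**Proof of Corollary 2.** If $\mathcal M$ does not halt, then $L$ has all four properties. If it halts, the functions $(1+g)/2$ show that $L$ is not locally common, so it has none of them. Each property is therefore $\Pi_1$-hard.

By continuity, a failure of the Sidorenko or common inequality is witnessed by a rational-valued function on some $\mathbb F_p^n$. Such a witness is checked by a finite calculation. So these two properties lie in $\Pi_1$, which proves statement 1.

For fixed $n$, each inequality is decidable by Tarski's theorem on the theory of the real field. A computable bound on $n$ would thus contradict statement 1. This proves statement 2.

A theory as in statement 3 verifies every rational witness, so it proves commonness only for common systems. Suppose it did so for every Sidorenko system. Enumerating its proofs would then enumerate the non-halting machines, which is impossible. $\square$

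## 8. Proof of Theorem 3

The solutions of the system are the tuples
$$(x,\ x+h_1,\ x+h_2,\ x+h_1+h_2,\ x+h_3,\ x+h_1+h_3,\ x+h_2+h_3),$$
which are seven of the eight vertices of a cube. Let $S\subseteq\mathbb F_2^8$ be the zero set of the elliptic quadratic form
$$q(y)=y_1^2+y_1y_2+y_2^2+y_3y_4+y_5y_6+y_7y_8.$$
A nondegenerate quadratic form on $\mathbb F_2^{2j}$ is elliptic exactly when it has $2^{2j-1}-2^{j-1}$ zeros. For $j=4,3,2$ these numbers are $120,28,6$. In particular, $|S|=120$.

A quadratic polynomial sums to zero over the eight vertices of a cube. So if seven vertices lie in $S$, then all eight do.

Fix $x\in S$. The function $q_x(h)=q(x+h)$ is a quadratic form with the same polar form as $q$ and with 120 zeros, so it is elliptic. The solutions in $S$ with first coordinate $x$ correspond to the triples $(h_1,h_2,h_3)$ whose span is totally singular, meaning that $q_x$ vanishes on it.

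If $W$ is totally singular of dimension $i$, the induced form on $W^\perp/W$ is elliptic of dimension $8-2i$. The numbers of totally singular subspaces of dimensions $1,2,3$ are therefore
$$119,\qquad119\cdot27/3=1071,\qquad1071\cdot5/7=765.$$
A subspace of dimension $1$, $2$ or $3$ is spanned by $7$, $42$ or $168$ ordered triples respectively. So the number of solutions in $S$ is
$$120\,(1+119\cdot7+1071\cdot42+765\cdot168)=120\cdot174336.$$
The Sidorenko property would require at least
$$\frac{120^7}{256^3}=120\cdot\frac{15^6}{64}>120\cdot177978$$
solutions. Hence the system is not Sidorenko. $\square$
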